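\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem*{mainproblem}{Main Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\Drag}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
\allowdisplaybreaks
\title{Three-dimensional subsonic Euler flows past a wing\\ with a trailing vortex sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
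\begin{document}
\maketitle

\begin{abstract}
We prove the existence and local uniqueness of three-dimensional steady subsonic Euler flows past a wing in a wind tunnel, with a free vortex sheet leaving the trailing edge under the Kutta condition. The wing is a deformation of size $\eps$, periodic and analytic along the span, of a cylinder over a symmetric profile that need not be thin. The sheet is constructed over a distance of order $1/\eps$, on which its motion is nonlinear. From these solutions we derive the lifting-surface approximation, Prandtl's formula for the induced drag, and the description of the wake by an unsteady plane vortex sheet. A virial identity, valid without smallness, shows that the sheet behind a wing with drag $\Drag$ cannot remain a graph over a distance greater than $C|\Drag|^{-1/2}$. For sheets that are graphs, the order $1/\eps$ is therefore optimal.
\end{abstract}

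\section{Introduction}

Prandtl's theory of wings \cite{Prandtl} rests on a three-dimensional picture. When the circulation varies along the span, the streams from the two surfaces of a wing leave the trailing edge with the same speed and in different directions. They are separated by a vortex sheet, which is a free boundary. The kinetic energy left in the wake is paid for by a force on the wing, the induced drag. Three approximations are used to compute with this picture. The sheet is frozen to a plane, which gives lifting-surface theory. The drag is evaluated in a distant cross-section, the Trefftz plane. The roll-up of the sheet is replaced by an unsteady plane flow \cite{Krasny}. All three presuppose a steady solution of the Euler equations with such a sheet. To our knowledge, no subsonic solution of this kind has been constructed.

In two dimensions, subsonic potential flows past a profile were obtained by Bers \cite{Bers}. Subsonic contact discontinuities in plane nozzles were studied by Bae \cite{Bae}, by Chen, Huang, Wang and Xiang \cite{CHWX}, and by Chen, Deng and You \cite{CDY}. Motivated by Prandtl's theory, Chen, Xin and Zang \cite{CXZ} constructed plane flows past a thin airfoil with an attached vortex line. Chen, You and Zang \cite{CYZ}, whose paper is our starting point, did so in a semi-infinite nozzle with variable inlet data. In these plane flows the discontinuity comes from a difference between two incoming streams. A uniform stream produces no sheet in the plane, since equal pressures then force equal velocities.

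In three dimensions, the flows of Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO} have no wake. The results on subsonic contact discontinuities in \cite{BP,WZ,BY} assume axial symmetry, and those of Wang and Yu \cite{WY} concern supersonic flows. None of them contains a wing. We refer to O\.za\'nski \cite{Oz} for the state of the linear lifting-surface problem, which is itself open for general planforms.

In this paper, we solve the nonlinear problem for a wing that spans a wind tunnel. No stream function is available, and there is an obstacle that does not occur in the plane. The trailing edge fixes the initial position of the sheet, and the Kutta condition fixes its initial strength. Downstream, the sheet thus solves a Cauchy problem that is subject to the Kelvin--Helmholtz instability \cite{CO}. As for unsteady sheets \cite{SSBF}, this suggests analytic data. But a subsonic flow cannot be marched downstream, since the whole wake acts back on the wing, and the velocity is in general only H\"older continuous at the edge.

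We use H\"older norms in each section and analytic norms of Wiener type along the span, as Duchon and Robert \cite{DR} did for unsteady sheets. The radius of analyticity decreases downstream. The decrease is slow enough for the elliptic estimates to survive, and fast enough for integration along the wake to gain one spanwise derivative. After passing to the good unknown of Alinhac \cite{Alinhac}, the wing and the whole wake are treated by one contraction. A barrier at the trailing edge shows that the Kutta condition is nondegenerate, uniformly in the spanwise frequency and in the length of the tunnel. The upper bound on the length of the wake comes from a steady compressible counterpart of the virial identity of Alazard and Zuily \cite{AZ} for water waves.

Section~\ref{sec:reform} reduces the problem to a fixed domain. Sections~\ref{sec:linear} and~\ref{sec:nonlinear} solve the linear and the nonlinear problem, and Section~\ref{sec:recovery} returns to the physical flow. Prandtl's approximations are derived in Section~\ref{sec:prandtl}, and the virial identity in Section~\ref{sec:virial}.

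\subsection{Statement of the problem}

The coordinates $x$, $y\in\T=\R/2\pi\mathbb Z$ and $z$ are streamwise, spanwise and vertical. The tunnel is
\[
\mathcal N_L=(-\infty,L)\times\T\times(-h,h),
\]
with walls $z=\pm h$, exit $x=L$, and cross-sections $\mathcal C_x=\{x\}\times\T\times(-h,h)$. The reference profile is
\[
\mathcal A=\{(x,z):-\ell\le x\le0,\ |z|\le\tau(x)\},
\]
where $0<\tau<h$ on $(-\ell,0)$ and $\tau(-\ell)=\tau(0)=0$. We assume that $\partial\mathcal A\setminus\{0\}$ is a $C^3$ curve, and that $\tau$, extended by zero to $x>0$, is $C^3$ on $(-\ell,\infty)$. Thus the nose is round and the trailing edge is a cusp. The wing is
\[
\mathcal B=(\mathrm{id}+\zeta)(\mathcal A\times\T),
\]
where $\mathrm{id}+\zeta$ is a $C^1$ diffeomorphism and the vector field $\zeta$ has compact support in $\{-\ell-1<x<1,\ |z|<h\}$. The field $\zeta$ may describe incidence, camber, twist, taper and sweep. No symmetry is imposed on it.

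The gas is polytropic with exponent $\gamma>1$ and obeys the steady Euler equations
\begin{equation}\label{eq:euler}
\dv(\rho u)=0,\qquad \dv(\rho u\otimes u)+\nabla p=0,\qquad
\dv\Bigl(\rho u\Bigl(\frac{|u|^2}2+\frac{\gamma p}{(\gamma-1)\rho}\Bigr)\Bigr)=0.
\end{equation}
The incoming stream is uniform. Accordingly, we fix constants $S,B>0$ and look for flows with $u=\nabla\varphi$ off the sheet and
\begin{equation}\label{eq:bernoulli}
p=S\rho^\gamma,\qquad \frac{|u|^2}2+\frac{\gamma p}{(\gamma-1)\rho}=B.
\end{equation}
Then $\rho$ and $p$ are analytic functions of $u$ for $|u|^2<2B$. The mass flux $j(u)=\rho(u)u$ satisfies
\begin{equation}\label{eq:j}
j=-\nabla_up,\qquad Dj(u)=\rho\Bigl(I-\frac{\rho\,u\otimes u}{\gamma p}\Bigr).
\end{equation}
The matrix $Dj(u)$ is positive definite precisely when the flow is subsonic, that is, when $|u|<c_*:=(2B(\gamma-1)/(\gamma+1))^{1/2}$. We write $[f]=f^+-f^-$ for the jump from the lower to the upper side of a surface.

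\begin{mainproblem}[Subsonic flow past a wing]
Given $U\in(0,c_*)$, find a $C^1$ surface $\Sigma$ that joins the trailing edge to the exit, and a potential $\varphi$ on $\mathcal N_L\setminus(\mathcal B\cup\Sigma)$, with the following properties.
\begin{enumerate}
\item The velocity $u=\nabla\varphi$ is continuous up to the boundary from each side, the trailing edge included (the Kutta condition), and $\sup|u|<c_*$.
\item $\dv j(u)=0$, and $u\cdot n=0$ on the walls and on the wing.
\item $u^\pm\cdot n=0$ and $[p]=0$ on $\Sigma$.
\item $u\to U_-e_1$ uniformly as $x\to-\infty$, for some $U_-\in(0,c_*)$.
\item The exit pressure is $p(Ue_1)$. Equivalently, $|u|=U$ on $x=L$.
\end{enumerate}
\end{mainproblem}
\setcounter{problem}{1}

By elliptic regularity and \eqref{eq:bernoulli}, such a flow solves \eqref{eq:euler} classically off $\Sigma$. By property~3, it solves \eqref{eq:euler} weakly across $\Sigma$. The jump $[\varphi]$ is the circulation around the wing. The drag is
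\[
\Drag=\int_{\partial\mathcal B}p\,n_1\,dS,
\]
where $n$ points out of the fluid.

\subsection{Function spaces and the main results}

For $1<L\le\infty$, let $W=\{0\le x\le L,\ z=0\}$ and
\[
D_L=\bigl((-\infty,L)\times(-h,h)\bigr)\setminus(\mathcal A\cup W),\qquad D_L^+=D_L\cap\{z>0\}.
\]
The two sides $W^\pm$ of $W$ are regarded as distinct parts of $\overline{D_L}$, and $d(X,X')$ is the distance along paths in $D_L$. Each surface of the profile continues into one side of $W$. Hence the boundary of $D_L$ is $C^3$, apart from four right angles at the ends of the two exit segments. We denote the union of these segments by $O$.

Fix $\alpha\in(0,\frac12)$. We call $U\in(0,c_*)$ \emph{subcritical} if there is a symmetric subsonic plane flow past $\mathcal A$ with speed $U$ at infinity. This means a potential $\varphi_0$ on $D_\infty$, even in $z$, such that $u_0=\nabla\varphi_0$ has finite $C^{1,\alpha}(\overline{D_\infty})$ norm and
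\[
\sup|u_0|<c_*,\qquad\dv j(u_0)=0,\qquad u_0\cdot n=0\text{ on }\partial D_\infty,\qquad u_0\to Ue_1\text{ as }|x|\to\infty.
\]
These flows belong to the classical theory \cite{Bers,XX}. In particular, all small $U$ are subcritical: the stream-function equation, truncated near the sonic state, is uniformly elliptic, and its Dirichlet problem in $D_\infty$ has an odd solution with gradient $O(U)$. We regard $u_0$ as a field independent of $y$ and set
\[
\rho_0=\rho(u_0),\qquad j_0=j(u_0),\qquad A=Dj(u_0),\qquad \rho_U=\rho(Ue_1).
\]

Fix $\sigma_0>0$. The radius of analyticity is
\[
\sigma(x)=\sigma_0\Bigl(1-\frac{x_+}{2L}\Bigr),\qquad x_+=\max\{x,0\},
\]
with $\sigma\equiv\sigma_0$ if $L=\infty$. For $k\in\mathbb Z$, $\Lambda=1+|k|$, and a function $f$ of $X=(x,z)$ on $\overline{D_L}$, $W$ or $O$, let
\begin{equation}\label{eq:norm}
|f|_k=\Lambda^\alpha\sup_Xe^{\sigma(x)|k|}|f(X)|
+\sup_{X\ne X'}e^{\min\{\sigma(x),\sigma(x')\}|k|}\frac{|f(X)-f(X')|}{d(X,X')^\alpha}.
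\end{equation}
The space $\X$ consists of the functions $f=\sum_kf_k(X)e^{iky}$ for which
\[
\|f\|=\sum_{k\in\mathbb Z}|f_k|_k<\infty.
\]
Let $\|\cdot\|_*$ be the same norm on the full strip $\R\times[-h,h]$, with Euclidean distance and $\sigma\equiv\sigma_0$. The size of the deformation is
\[
\eps=\|\zeta\|_*+\|D\zeta\|_*.
\]
It is finite, for example, if $\zeta$ is a trigonometric polynomial in $y$ with $C^{1,\alpha}$ coefficients.

Fix an even $\chi\in C_c^\infty(-h,h)$ equal to one near zero. The sheet will be described by a function $\eta(x,y)$ with $\eta=\eta_x=0$ at $x=0$, extended by zero to $x<0$, through
\begin{equation}\label{eq:Phi}
\xi=\zeta+\chi(z)\eta(x,y)e_3,\qquad\Phi=\mathrm{id}+\xi,\qquad\Sigma=\Phi(W\times\T).
\end{equation}
For $x\ge1$ it is the graph $z=\eta(x,y)$. Unless stated otherwise, constants depend only on the gas, $\mathcal A$, $h$, $u_0$, $\alpha$, $\sigma_0$ and $\chi$. They never depend on $L$, $k$ or $\eps$.

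\begin{theorem}[Existence and uniqueness]\label{thm:main}
Let $U$ be subcritical. There are positive constants $c_0,L_0,\mu,C$ such that, if
\[
L_0\le L<\infty,\qquad\eps L\le c_0,
\]
then the Main Problem has a solution with a sheet of the form \eqref{eq:Phi} and
\begin{equation}\label{eq:mainest}
\|u\circ\Phi-u_0\|+\|\eta_x\|+L^{-1}\|\eta_y\|\le C\kappa,\qquad\kappa:=\eps+e^{-\mu L}.
\end{equation}
The sheet joins both surfaces of the wing with $C^{1,\alpha}$ regularity, and $|U_--U|\le C\kappa^2$. The pair $(u,\Sigma)$ is unique among solutions of the form \eqref{eq:Phi} that satisfy \eqref{eq:mainest}.
\end{theorem}

The term $e^{-\mu L}$ appears because the pressure of $u_0$ is not exactly constant on the exit.

Next, fix a field $\zeta^1$ of size one. The associated \emph{lifting-surface problem} asks for a function $w^1$ on $D_\infty\times\T$, with $\nabla w^1\in\X$, such that
\begin{equation}\label{eq:LS}
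\begin{cases}
\dv(A\nabla w^1)=0&\text{in }D_\infty\times\T,\\
\bigl(A\nabla w^1+\curl(j_0\times\zeta^1)\bigr)\cdot n=0&\text{on }\partial\mathcal A\times\T\text{ and on the walls},\\
[w^1_x]=[w^1_z]=0&\text{on }W\times\T,\\
\int_{\mathcal C_x}(A\nabla w^1)_1=0&\text{for }x>1.
\end{cases}
\end{equation}
Its circulation $[w^1]=\Gamma^1(y)=\sum_k\Gamma^1_ke^{iky}$ does not depend on $x$.

\begin{theorem}[Prandtl's approximations]\label{thm:prandtl}
Problem \eqref{eq:LS} has a solution, unique up to a constant. The function $\Gamma^1$ is nonconstant unless $\zeta^1$ lies in a proper closed linear subspace. Let $\zeta=\eps\zeta^1$, and choose $L=L_\eps$ so that $\eps L_\eps\le c_0$ and $e^{-\mu L_\eps}=o(\eps)$. As $\eps\to0$, the flows of Theorem~\ref{thm:main} have the following properties.
\begin{enumerate}
\item[(i)] $\eps^{-1}[\varphi\circ\Phi]\to\Gamma^1$ locally uniformly on $[0,\infty)\times\T$.
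\item[(ii)] The drag is
\begin{equation}\label{eq:prandtl}
\Drag=\eps^2\,\frac{\pi\rho_U}2\sum_{k\in\mathbb Z}k\tanh(kh)\,|\Gamma^1_k|^2+o(\eps^2).
\end{equation}
\item[(iii)] Suppose that $\eps L_\eps\to T>0$. Every sequence $\eps\to0$ has a subsequence along which $\eta(t/\eps,y)$ and $\eps^{-1}[\varphi\circ\Phi](t/\eps,y)$ converge, with all their $y$-derivatives, locally uniformly on $[0,T)\times\T$. The limits $\eta^*,\Gamma^*$ are Lipschitz in $t$ and analytic in $y$, and they solve the plane incompressible vortex sheet problem
\begin{equation}\label{eq:BR}
\begin{gathered}
U\eta^*_t+V_2^\pm\eta^*_y=V_3^\pm,\qquad U\Gamma^*_t+\tfrac12(V_2^++V_2^-)\Gamma^*_y=0,\\
\eta^*(0,\cdot)=0,\qquad\Gamma^*(0,\cdot)=\Gamma^1.
\end{gathered}
\end{equation}
Here $V=(V_2,V_3)$ is the field on $\T\times(-h,h)$ that is free of divergence and curl off $z=\eta^*$, is tangent to the walls with zero circulation along them, and satisfies $[V_2+\eta^*_yV_3]=\Gamma^*_y$.
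\end{enumerate}
\end{theorem}

For a generic $\zeta^1$, the velocity therefore does jump across $\Sigma$, and the drag is positive. Formula \eqref{eq:prandtl} is Prandtl's induced drag, with the factor $\tanh(kh)$ accounting for the walls.

The last theorem requires neither smallness nor analyticity.

\begin{theorem}[Roll-up distance]\label{thm:rollup}
Let $1<L\le\infty$, and let a flow past an arbitrary wing $\mathcal B$ have properties 1--4 of the Main Problem. Suppose that $\inf_{x>1}u_1>0$ and that, for $1<x<L$, the sheet meets $\mathcal C_x$ transversally in a simple closed curve $\Sigma_x$ that separates the walls. There is a constant $C$, depending only on the gas, $h$ and $U_-$, such that the following hold.
\begin{enumerate}
\item[(i)] The lengths of these curves satisfy $|\Drag|\,|x-x'|\le C(|\Sigma_x|+|\Sigma_{x'}|)$.
\item[(ii)] If each $\Sigma_x$ is a graph over $y$ and $\Drag\ne0$, then $L\le1+C|\Drag|^{-1/2}$.
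\item[(iii)] If $L=\infty$ and the $\Sigma_x$ are graphs of uniformly bounded slope, then $[u]=0$ for $x>1$.
\end{enumerate}
\end{theorem}

When $\Gamma^1$ is nonconstant, (ii) and \eqref{eq:prandtl} show that the flows of Theorem~\ref{thm:prandtl} cannot be continued, with a sheet that is a graph, beyond a distance of order $1/\eps$. This agrees with the engineering rule that the roll-up distance is inversely proportional to the loading \cite{SS}. By (iii), the nearly flat infinite wakes of the plane theory have no counterpart here. This is the reason for placing the exit at a finite distance.

\begin{remark}
If $\zeta_1,\zeta_3$ are even in $y$ and $\zeta_2$ is odd, uniqueness gives $u_2=0$ on $y=0$ and $y=\pi$. Theorem~\ref{thm:main} then describes a wing mounted between the side walls of a rectangular tunnel. We do not treat wings with free tips, trailing edges of positive angle, or the sheared inflows allowed in \cite{CYZ}. Nor do we prove that analyticity in $y$ is necessary.
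\end{remark}

\section{Reformulation of the Main Problem}\label{sec:reform}

\subsection{The reference flow and the weighted norms}

On $W$ we write $u_0=q(x)e_1$ and $j_0=m(x)e_1$. By \eqref{eq:j}, $A_{12}=A_{23}=0$ and $A_{22}=\rho_0$ everywhere, and $A$ is diagonal on $W$ and on the walls.

\begin{lemma}\label{lem:ref}
We have $\inf_{x\ge0}q>0$. For some $\mu>0$, the field $e^{2\mu x}(u_0-Ue_1)$ has finite $C^{1,\alpha}$ norm on $\{x\ge0\}$.
\end{lemma}
\begin{proof}
The stream function $\psi_0$ of $j_0$ solves $\dv(\rho_0^{-1}\nabla\psi_0)=0$ in $D_\infty^+$. It vanishes on the lower boundary, equals $\rho_UUh$ on the upper wall, and tends to $\rho_UUz$ at infinity. Hence it is positive. The lower boundary is $C^3$ at each point with $x\ge0$, so Hopf's lemma gives $q>0$ there. Also $q\to U$.

In $(0,\infty)\times(0,h)$, the bounded function $u_{0,3}$ solves $\dv(A\nabla u_{0,3})=0$ and vanishes on the horizontal sides. By the Phragm\'en--Lindel\"of principle and Schauder estimates, it decays exponentially in $C^{1,\alpha}$. The identities $\partial_zu_{0,1}=\partial_xu_{0,3}$ and $A:Du_0=0$ give the same decay for $u_{0,1}-U$.
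\end{proof}

For a function $f$ on $W$ or on $W\times\T$, let $\I f(x)=\int_0^xf(s)\,ds$.

\begin{lemma}\label{lem:calc}
\textup{(i)} $\|fg\|\le\|f\|\,\|g\|$.

\textup{(ii)} Let $R(u,Y)=\sum_\nu R_\nu(u)Y^\nu$ be holomorphic near $\{u\in\R^3:|u|\le c_*\}\times\{0\}$. Then $\|R_\nu(u_0)\|\le C^{1+|\nu|}$. In particular, the series for $R(u_0,Y)$ converges in $\X$ when $\|Y\|$ is small.

\textup{(iii)} For finite $L$, we have $\Lambda|\I f|_k\le CL|f|_k$ and $|e^{-\mu x}\I f|_k\le C|f|_k$. Hence
\[
\|\I f\|+\|\partial_y\I f\|\le CL\|f\|,\qquad\|e^{-\mu x}\I f\|\le C\|f\|.
\]
\end{lemma}
\begin{proof}
Since $\sigma\ge0$ and $1+|k+l|\le(1+|k|)(1+|l|)$, we have $|fg|_{k+l}\le|f|_k|g|_l$. This gives (i). For functions independent of $y$, the norm $\|\cdot\|$ is the $C^\alpha$ norm, so (ii) follows from Cauchy's estimates.

For (iii), let $N=\sup e^{\sigma|k|}|f|$. Then
\[
e^{\sigma(x)|k|}|\I f(x)|\le N\int_0^xe^{-\sigma_0|k|(x-s)/(2L)}\,ds\le N\min\Bigl\{x,\frac{2L}{\sigma_0|k|}\Bigr\}.
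\]
Treating the pairs with $|x-x'|\le1/\Lambda$ and $|x-x'|>1/\Lambda$ separately, we find that every function $g$ of $x$ satisfies
\[
|g|_k\le C\Lambda^\alpha\sup e^{\sigma|k|}\bigl(|g|+\Lambda^{-1}|g'|\bigr).
\]
We apply this to $g=\Lambda\I f$ and to $g=e^{-\mu x}\I f$.
\end{proof}

\subsection{Reduction to an elliptic problem in a fixed domain}

Let $\Phi$ be given by \eqref{eq:Phi}, and suppose that $P:=D\xi=(\partial_j\xi_i)$ satisfies $|P|\le\frac12$. Then $\Phi$ is a diffeomorphism of $\overline{\mathcal N_L}$ that preserves the walls and the exit. It maps $\mathcal A\times\T$ onto $\mathcal B$, because $\eta=0$ for $x\le0$. We define the unknown $w$ on $D_L\times\T$ by
\begin{equation}\label{eq:good}
\varphi\circ\Phi=\varphi_0+\xi\cdot u_0+w.
\end{equation}
The first two terms on the right do not jump across $W$, so $[w]=[\varphi\circ\Phi]$. Differentiating \eqref{eq:good} and using the symmetry of $Du_0$, we get
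\begin{equation}\label{eq:v}
u\circ\Phi=u_0+v,\qquad(I+P)^{\mathsf T}v=Z:=\nabla w+(\xi\cdot\nabla)u_0.
\end{equation}
The first component of this relation reads
\begin{equation}\label{eq:v1}
v_1+\xi_x\cdot v=w_x+(\xi\cdot\nabla)u_{0,1}.
\end{equation}

By Piola's identity, the mass equation and all the slip conditions say that
\[
M=\adj(I+P)\,j(u_0+v)
\]
is divergence free and tangent to $\partial\mathcal A\times\T$, to the walls, and to both sides of $W\times\T$. Define $R=R(u_0,P,Z)$ by
\[
\adj(I+P)\bigl(j(u_0+v)-j_0\bigr)=AZ+R.
\]
Every term of the Taylor series of $R$ in $(P,Z)$ has degree at least two and contains a factor $Z$. We now use the identities
\begin{gather*}
\adj(I+P)=(1+\operatorname{tr}P)I-P+\adj P,\qquad A(\xi\cdot\nabla)u_0=(\xi\cdot\nabla)j_0,\\
\curl(j_0\times\xi)=(\dv\xi)j_0+(\xi\cdot\nabla)j_0-(j_0\cdot\nabla)\xi,
\end{gather*}
the last of which relies on $\dv j_0=0$. They give
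\begin{equation}\label{eq:M}
M=j_0+\curl(j_0\times\chi\eta e_3)+A\nabla w+F,
\end{equation}
where
\begin{equation}\label{eq:F}
F=\curl(j_0\times\zeta)+(\adj P)j_0+R.
\end{equation}
The second term on the right of \eqref{eq:M} is divergence free. It vanishes for $x\le0$ and near the walls, and its third component on $W^\pm\times\T$ is $-(m\eta)_x$.

On $W\times\T$, the last term of \eqref{eq:v1} equals $\xi_1q'$ on both sides. Hence
\begin{equation}\label{eq:g}
[\,|u_0+v|^2\,]=2q\bigl([w_x]-g\bigr),\qquad g:=\Bigl[\xi_x\cdot v-\frac{|v|^2}{2q}\Bigr].
\end{equation}
To put the exit condition in conormal form, let $a_L=A_{11}(L,0)$ and define on $O\times\T$
\begin{equation}\label{eq:G}
G=(A\nabla w+F)_1-\frac{a_L}{2q(L)}\bigl(|u_0+v|^2-U^2\bigr).
\end{equation}
For every pair $(w,\eta)$, whether or not it is a solution, \eqref{eq:g} gives the compatibility condition
\begin{equation}\label{eq:compat}
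[G-F_1]=a_Lg\qquad\text{at }(x,z)=(L,0).
\end{equation}

Properties 2, 3 and 5 of the Main Problem are now equivalent to
\begin{equation}\label{eq:sys}
\begin{cases}
\dv(A\nabla w+F)=0&\text{in }D_L\times\T,\\
(A\nabla w+F)\cdot n=0&\text{on }\partial\mathcal A\times\T\text{ and on the walls},\\
[(A\nabla w+F)_3]=0,\quad[w_x]=g&\text{on }W\times\T,\\
(A\nabla w+F)_1=G&\text{on }O\times\T,
\end{cases}
\end{equation}
together with
\begin{equation}\label{eq:eta}
(m\eta)_x=(A\nabla w+F)_3\qquad\text{on }W\times\T.
\end{equation}
Let $\mathcal Y$ be the Banach space of real pairs $(w,\eta)$, with $w$ taken modulo constants and $\eta=\eta_x=0$ at $x=0$, normed by
\[
\|(w,\eta)\|_{\mathcal Y}=\|\nabla w\|+\|\eta_x\|.
\]
The Kutta condition is contained in the requirement $\nabla w\in\X$.

\begin{problem}[Reformulated problem]\label{prob:ref}
Find $(w,\eta)\in\mathcal Y$ satisfying \eqref{eq:sys} and \eqref{eq:eta}, with $F,g,G$ given by \eqref{eq:F}--\eqref{eq:G}.
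\end{problem}

\begin{theorem}[Solvability of the reformulated problem]\label{thm:ref}
There are positive constants $\delta_0,c_0,L_0,C$ such that, if $L_0\le L<\infty$ and $\eps L\le c_0$, Problem~\ref{prob:ref} has exactly one solution with $\|(w,\eta)\|_{\mathcal Y}\le\delta_0/L$. It satisfies $\|(w,\eta)\|_{\mathcal Y}\le C\kappa$.
\end{theorem}

\section{The linear problem}\label{sec:linear}

\begin{problem}[Linear problem]\label{prob:lin}
Given $F,g,G\in\X$ satisfying \eqref{eq:compat}, find a solution of \eqref{eq:sys} whose gradient is bounded and continuous on $\overline{D_L}\times\T$. If $L=\infty$, we take $g=0$ and replace the exit condition by the requirement that $A\nabla w+F$ have zero flux through the cross-sections.
\end{problem}

\begin{theorem}[Solvability of the linear problem]\label{thm:lin}
There are $L_0$ and $C$ such that, for $L_0\le L\le\infty$, Problem~\ref{prob:lin} has a solution, unique up to a constant, and
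\[
\|\nabla w\|\le C\bigl(\|F\|+L\|g\|+\|G\|\bigr).
\]
The last two terms are absent if $L=\infty$.
\end{theorem}

The coefficients do not depend on $y$, so we treat one Fourier mode at a time and omit its index. With primes denoting the $(x,z)$ components, the equation is
\begin{equation}\label{eq:mode}
-\dv'(A'\nabla'w+F')+k^2\rho_0w=ikF_2\qquad\text{in }D_L.
\end{equation}
Reflection in $z$ splits the problem in two.

In the \emph{even problem}, $w,F_1,F_2,G$ are even and $F_3$ is odd. The conditions on $W$ reduce to $(A'\nabla'w+F')\cdot n=0$ on $W^\pm$. This is a pure conormal problem.

In the \emph{odd problem}, the parities are reversed. The flux condition on $W$ holds automatically, and the other condition becomes
\begin{equation}\label{eq:dir}
w=\pm\mathsf d\quad\text{on }W^\pm,\qquad\mathsf d=\vartheta+\tfrac12\I g,
\end{equation}
with a constant $\vartheta\in\mathbb C$. Condition \eqref{eq:compat} becomes
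\begin{equation}\label{eq:compat2}
(G-F_1)(L,0+)=a_L\mathsf d'(L).
\end{equation}
We first regard $\vartheta$ as given, and later choose it so that $\nabla w$ is bounded at the trailing edge. Put
\[
N=\Lambda^{-\alpha}\bigl(|F|_k+|G|_k+|\mathsf d'|_k+\Lambda|\mathsf d|_k\bigr),
\]
with $\mathsf d=0$ in the even problem.

\subsection{Localized energy estimates}

\begin{lemma}\label{lem:energy}
If $L_0$ is large, the even and the odd problem have weak solutions such that
\begin{equation}\label{eq:energy}
\Lambda^2\int_{D_L\cap B_{1/\Lambda}(X_0)}\bigl(|\nabla'w|^2+\Lambda^2|w|^2\bigr)\le CN^2e^{-2\sigma(x_0)|k|}
\end{equation}
for all $X_0=(x_0,z_0)\in\overline{D_L}$. They are unique among solutions for which the left side is bounded in $X_0$. In the even problem with $k=0$, the term $|w|^2$ is omitted and uniqueness holds up to a constant.
\end{lemma}
\begin{proof}
\textbf{Step 1. The coercive cases.}
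Suppose that $k\ne0$ or that the problem is odd. In the odd problem, we subtract from $w$ the function
\[
\operatorname{sgn}(z)\,\mathsf d(x_+)\bigl(1-\Lambda r_0^{-1}\operatorname{dist}(X,W)\bigr)_+,\qquad r_0=\tfrac12\min\{1,\ell,h\}.
\]
The remainder $\tilde w$ vanishes on $W^\pm$. Being odd, it also vanishes on the axis ahead of the profile. Such functions satisfy a Poincar\'e inequality uniformly in $L$, as one sees by using vertical segments outside a fixed neighbourhood of $\mathcal A$. In the even problem, let $\tilde w=w$. In both cases the quadratic form of \eqref{eq:mode} dominates $c\int(|\nabla'\psi|^2+\Lambda^2|\psi|^2)$ on the relevant functions $\psi$. By the trace inequality it also dominates $c\Lambda\int_O|\psi|^2$.

Let $\mathsf e=\exp(-\delta\Lambda|X-X_0|)$ and test the equation with $\mathsf e^2\tilde w$. Since $|\nabla\mathsf e|\le\delta\Lambda\mathsf e$, the terms quadratic in $\tilde w$ that contain $\nabla\mathsf e$ are absorbed if $\delta\in(0,1)$ is a small fixed constant. We obtain
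\[
\int_{D_L}\mathsf e^2\bigl(|\nabla'\tilde w|^2+\Lambda^2|\tilde w|^2\bigr)
\le CN^2\Bigl(\int_{D_L}\mathsf e^2e^{-2\sigma|k|}+\frac1\Lambda\int_O\mathsf e^2e^{-2\sigma|k|}\Bigr).
\]
Choose $L_0\ge\sigma_0/\delta$, so that $|\sigma'|\le\delta/2$. The right side is then at most $CN^2\Lambda^{-2}e^{-2\sigma(x_0)|k|}$, and \eqref{eq:energy} follows. The test function is admissible whenever the local energies are bounded, which proves uniqueness. For existence, we cut off the data of the problem for $\tilde w$ at large $|x|$, apply the Lax--Milgram theorem, and pass to the limit using the same estimate.

\smallskip\noindent\textbf{Step 2. The even problem with $k=0$.}
In $D_L^+$, write $A'\nabla'w+F'=(\psi_z,-\psi_x)$. The boundary conditions say that $\psi=0$ on the lower boundary, $\psi(L,z)=\int_0^zG$, and $\psi=\int_0^hG$ on the upper wall. If $L=\infty$, then $\psi=0$ on the whole boundary. Since $D_L^+$ is simply connected, the problem is equivalent to this Dirichlet problem for
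\[
\curl'\bigl(A'^{-1}((\psi_z,-\psi_x)-F')\bigr)=0.
\]
This is a uniformly elliptic equation in divergence form, and the boundary values have an extension with Lipschitz norm at most $CN$. Step~1 applies to $\psi$ and gives the result.
\end{proof}

The same weighted test functions, formed with positive parts, prove the weak maximum principle in $D_L^+$ for solutions of the odd problem with bounded local energies.

\subsection{The trailing edge}

Let $B^+_\varrho=\{(s,t)=(r\cos\theta,r\sin\theta):r<\varrho,\ 0<\theta<\pi\}$, and set $\mathfrak s=r^{1/2}\sin(\theta/2)$. Consider weak solutions $w\in H^1(B_1^+)$ of
\begin{equation}\label{eq:mixed}
\begin{gathered}
-\dv(a\nabla w+H)+bw=f\quad\text{in }B_1^+,\\
w=\mathsf d\quad\text{on }\theta=0,\qquad(a\nabla w+H)\cdot n=0\quad\text{on }\theta=\pi.
\end{gathered}
\end{equation}
Here $a>0$ and $b\ge0$ are scalar functions. The constants in the next lemma depend only on $\alpha$ and on bounds for $\|a\|_{C^{1,\alpha}}$, $\sup a^{-1}$ and $\sup b$.

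\begin{lemma}\label{lem:edge}
\textup{(i)} There is a number $\K(w)$, linear in $w$, such that
\[
|\K(w)|+\|w-\K(w)\mathfrak s\|_{C^{1,\alpha}(\overline{B^+_{1/2}})}
\le C\bigl(\|w\|_{L^2}+\|H\|_{C^\alpha}+\|f\|_{L^\infty}+\|\mathsf d\|_{C^{1,\alpha}}\bigr).
\]

\textup{(ii)} Suppose that $H=0$, $\mathsf d=0$, $f\ge0$, $w\ge0$ and $w\not\equiv0$. Then $\K(w)>0$, and $\K(w)\ge C^{-1}\inf f$.
\end{lemma}
\begin{proof}
(i) The radius of the half-disk is decreased slightly at each step below. The bi-Lipschitz map $(r,\theta)\mapsto(r,\theta/2)$, followed by even reflection, turns \eqref{eq:mixed} into a Dirichlet problem with bounded measurable coefficients. Hence $w\in C^\beta$ for some $\beta\in(0,\alpha]$, with an estimate, by \cite[Theorems 8.25 and 8.29]{GT}.

The product $aw$ satisfies
\[
-\dv\bigl(\nabla(aw)+H-w\nabla a\bigr)=f-bw,
\]
where $H-w\nabla a\in C^\beta$. Subtract from $aw$ a $C^{1,\beta}$ solution of this equation that satisfies the conormal condition on the whole diameter. Then subtract an affine function of $s$. We are left with a harmonic function $\mathfrak h$ whose normal derivative vanishes on $\theta=\pi$, and whose values on $\theta=0$ are $C^{1,\beta}$ and vanish, with their derivative, at the origin.

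Use the variable $\omega=(s+it)^{1/2}$ and reflect evenly across the imaginary axis. Then $\mathfrak h$ is harmonic in a half-disk, with values $\mathfrak h_0(\nu)=O(|\nu|^{2+2\beta})$ on the diameter. Up to a function that extends harmonically across the diameter and vanishes on it, $\mathfrak h$ equals the Poisson integral
\[
\frac1\pi\int\mathfrak h_0(\nu)\operatorname{Im}\frac1{\nu-\omega}\,d\nu.
\]
We compare the kernel with $\operatorname{Im}(\omega/\nu^2+\omega^2/\nu^3)$. For $|\nu|>2|\omega|$ the difference is $O(|\omega|^3\nu^{-4})$, and it contributes $O(|\omega|^{2+2\beta})$ because $\beta<\frac12$. For $|\nu|\le2|\omega|$ each of the two kernels contributes $O(|\omega|^{2+2\beta})$ because $\beta>0$. Therefore
\[
\mathfrak h=c_1\operatorname{Im}\omega+c_2\operatorname{Im}\omega^2+O(|\omega|^{2+2\beta}).
\]
Evenness in $\operatorname{Re}\omega$ gives $c_2=0$, so $|\mathfrak h-c_1\mathfrak s|\le Cr^{1+\beta}$. Scaled Schauder estimates on dyadic half-annuli then give $\mathfrak h-c_1\mathfrak s\in C^{1,\beta}$.

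In particular $w\in C^{1/2}$, and the argument can be repeated with $\beta=\alpha$. Since $(a^{-1}-a(0)^{-1})\mathfrak s\in C^{1,\alpha}$, assertion (i) holds with $\K(w)=c_1/a(0)$.

(ii) By (i), $w=\K(w)r^{1/2}+O(r)$ on $\theta=\pi$. In the variable $\omega$, after even reflection, $w$ solves
\[
-\dv(a\nabla w)+4|\omega|^2bw=4|\omega|^2f\ge0
\]
in a half-disk, with $a$ Lipschitz, and it vanishes on the diameter. Hopf's lemma gives $\K(w)>0$.

For the lower bound, we use the barrier
\[
\mathfrak b=\mathfrak s+r-s-3r^2.
\]
It is nonpositive on $r=1$ and on $\theta=0$, and its normal derivative vanishes on $\theta=\pi$. Since $\Delta\mathfrak b=r^{-1}-12$ and $|\nabla\mathfrak b|\le Cr^{-1/2}$,
\[
-\dv(a\nabla\mathfrak b)+b\,\mathfrak b\le-\frac ar+\frac C{r^{1/2}}\le C_1.
\]
The comparison principle gives $w\ge C_1^{-1}(\inf f)\,\mathfrak b$. We conclude by letting $r\to0$ along $\theta=\pi$.
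\end{proof}

\subsection{The Kutta condition and proof of Theorem~\ref{thm:lin}}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
\textbf{Step 1. Estimates away from the trailing edge.}
Let $w$ be given by Lemma~\ref{lem:energy}. Dilate by the factor $\Lambda$ about a point $X_0$, and consider $\Lambda w$. In the even problem with $k=0$, first subtract its local mean. The dilated coefficients and boundaries are uniformly regular. The local $L^2$ norm of $\Lambda w$, the $C^\alpha$ norms of $F$ and $G$, and the $C^{1,\alpha}$ norm of $\Lambda\mathsf d$ are all at most $CNe^{-\sigma(x_0)|k|}$. We use the $C^{1,\alpha}$ estimates for divergence-form equations with $C^\alpha$ coefficients, in the interior and at Dirichlet or conormal boundaries \cite[Section 8.11]{GT}, \cite[Chapter 5]{Lieb}. In the original variables they give
\begin{equation}\label{eq:local}
\sup\bigl(|\nabla'w|+|kw|\bigr)+\Lambda^{-\alpha}\bigl([\nabla'w]_{C^\alpha}+[kw]_{C^\alpha}\bigr)\le CNe^{-\sigma(x_0)|k|}
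\end{equation}
on a neighbourhood of $X_0$ of size comparable to $1/\Lambda$. This covers all points except those near the exit corners and, in the odd problem, those near the trailing edge.

At an exit corner we reflect across the horizontal side, on which $A_{13}=0$. Suppose first that this side carries the conormal condition. Choose $\Psi\in C^{1,\alpha}$, with controlled norm, such that $A_{33}\Psi_z=-F_3$ on the side. Replacing $(w,F')$ by $(w-\Psi,F'+A'\nabla'\Psi)$ makes $F_3$ vanish there, and we reflect $w$ evenly.

Suppose next that the side is $W^+$ in the odd problem. Replace $(w,F')$ by $(w-\mathsf d,F'+A'\nabla'\mathsf d)$. By \eqref{eq:compat2}, we now have $F_1=G$ at the corner. Choose $\Psi\in C^{1,\alpha}$ with $\Psi_z=F_1$ on the side. Subtract the divergence-free field $(\Psi_z,-\Psi_x)$ from $F'$, and $\Psi_z$ from $G$. Then $F_1$ and $G$ vanish at $z=0$, and we reflect $w$ oddly.

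In both cases the reflected function solves a conormal problem on a half-disk, with $C^\alpha$ leading coefficients and fluxes and with bounded lower-order terms. So \eqref{eq:local} holds at the corners.

\smallskip\noindent\textbf{Step 2. The singular coefficient.}
Consider the odd problem near the upper side of the trailing edge. There $A'\in C^{1,\alpha}$ and the boundary is $C^3$. Isothermal coordinates, followed by a conformal map, give a $C^{2,\alpha}$ chart that flattens the boundary, sends $W^+$ to the positive axis, and replaces $A'$ by the scalar $a=(\det A')^{1/2}$. The chart does not depend on $k$ or $L$. After dilation by a fixed large multiple of $\Lambda$, the problem has the form \eqref{eq:mixed}, with uniform bounds. Moreover, $b\ge c>0$ if $k\ne0$.

Let $w^0$ be the solution with $\vartheta=0$, and let $N^0$ be the corresponding value of $N$. Lemmas~\ref{lem:energy} and~\ref{lem:edge}(i) give
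\begin{equation}\label{eq:K0}
\Lambda|\K(w^0)|\le CN^0e^{-\sigma_0|k|}.
\end{equation}
Let $w^\circ$ be the odd solution with $F=0$, $G=0$ and $\mathsf d=1$. The solution for a general $\vartheta$ is $w^0+\vartheta w^\circ$. We claim that
\begin{equation}\label{eq:nondeg}
\K(w^\circ)\le-c<0\qquad\text{uniformly in $k$ and $L$.}
\end{equation}
By the maximum principle, $\psi=1-w^\circ$ is nonnegative in $D_L^+$. Near the edge it solves \eqref{eq:mixed} with $H=0$, $\mathsf d=0$ and $f=b$, and $\K(\psi)=-\K(w^\circ)$. For $k\ne0$, the claim follows from Lemma~\ref{lem:edge}(ii).

For $k=0$, note that $\psi=1$ on the axis ahead of the profile. Let $\psi_1$ be the bounded solution of the same equation in $D_L^+\cap\{x<1\}$ that vanishes on $x=1$ and satisfies the boundary conditions of $\psi$ elsewhere. It does not depend on $L$, and $0<\psi_1\le\psi$ in the interior. Hence $\K(\psi)\ge\K(\psi_1)>0$, which proves \eqref{eq:nondeg}.

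\smallskip\noindent\textbf{Step 3. Conclusion.}
The gradient of $w^0+\vartheta w^\circ$ is bounded near the edge if and only if
\[
\vartheta=-\K(w^0)/\K(w^\circ).
\]
Together with Lemma~\ref{lem:energy}, this proves uniqueness. For this $\vartheta$, \eqref{eq:K0} and \eqref{eq:nondeg} give $\Lambda|\vartheta|e^{\sigma_0|k|}\le CN^0$. Since $\sigma\le\sigma_0$ on $W$, it follows that $N\le CN^0$. By Lemma~\ref{lem:edge}(i), estimate \eqref{eq:local} now holds at the trailing edge as well.

In \eqref{eq:norm}, pairs of points at distance at least $c/\Lambda$ are controlled by the supremum term. Restoring the index $k$ and using Lemma~\ref{lem:calc}(iii), we obtain
\[
|\nabla'w_k|_k+|kw_k|_k\le C\bigl(|F_k|_k+L|g_k|_k+|G_k|_k\bigr).
\]
Summation over $k$ completes the proof. By uniqueness, real data give a real gradient.
\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

The spanwise slope $\eta_y$ is larger than $v$ and $\eta_x$ by a factor $L$, and Theorem~\ref{thm:lin} loses a factor $L$ on $g$. The length $1/\eps$ can be reached because these two losses are never multiplied: $g$ is quadratic in $v$ and $\xi_x$ alone.

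\begin{proof}[Proof of Theorem~\ref{thm:ref}]
\textbf{Step 1. Estimates of the data.}
Let $\delta=\delta_0/L$, with $\delta_0$ small, and assume $c_0\le\delta_0$, so that $\eps\le\delta$. Consider two pairs in the closed ball of radius $\delta$ in $\mathcal Y$. Let $\mathfrak d$ be their distance, and let $\Delta$ denote the difference of the corresponding quantities.

Since $\eta_x=0$ at $x=0$, the extension of $\eta_x$ by zero has the same norm as $\eta_x$. Writing $\eta\,\partial_zu_0=(e^{-\mu x_+}\eta)(e^{\mu x_+}\partial_zu_0)$ and using Lemmas~\ref{lem:ref} and~\ref{lem:calc}, we get
\begin{equation}\label{eq:xi}
\|(\xi\cdot\nabla)u_0\|+\|\xi_x\|\le C(\eps+\|\eta_x\|),\qquad\|P\|\le C(\eps+L\|\eta_x\|).
\end{equation}
These quantities are affine in $\eta$, so their differences obey the same bounds without $\eps$. With \eqref{eq:v}, it follows that
\begin{gather*}
\|Z\|+\|v\|+\|\xi_x\|+L^{-1}\|P\|\le C\delta,\\
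\|\Delta Z\|+\|\Delta v\|+\|\Delta\xi_x\|+L^{-1}\|\Delta P\|\le C\mathfrak d.
\end{gather*}
Here we used $\|\Delta v\|\le C\|\Delta Z\|+C\delta\|\Delta P\|$.

The adjugate is quadratic and vanishes on matrices of rank one. Since $P=D\zeta+e_3\otimes\nabla(\chi\eta)$, the matrix $\adj P$ is affine in $\eta$, and $\|\Delta\adj P\|\le C\eps\|\Delta P\|$. Lemma~\ref{lem:calc}(ii) and the structure of $R$ then give
\[
\|\Delta F\|\le C\bigl(\delta_0\|\Delta Z\|+\delta\|\Delta P\|\bigr)\le C\delta_0\mathfrak d.
\]
By \eqref{eq:g},
\[
L\|\Delta g\|\le CL\delta\mathfrak d=C\delta_0\mathfrak d.
\]
On the exit, \eqref{eq:v1} and \eqref{eq:G} give
\begin{align*}
G-F_1={}&\bigl((A-a_LI)\nabla w\bigr)_1+a_L\Bigl(e_1-\frac{u_0}{q(L)}\Bigr)\cdot v-a_L(\xi\cdot\nabla)u_{0,1}\\
&+a_L\,\xi_x\cdot v-\frac{a_L}{2q(L)}\bigl(|v|^2+|u_0|^2-U^2\bigr).
\end{align*}
By Lemma~\ref{lem:ref}, each term in the first line has Lipschitz constant at most $Ce^{-\mu L}$. Therefore
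\[
\|\Delta G\|\le C(\delta_0+e^{-\mu L})\mathfrak d.
\]
Finally, at $(w,\eta)=0$ we have $\|F\|\le C\eps$, $L\|g\|\le CL\eps^2\le C\eps$, and $\|G\|\le Ce^{-2\mu L}$.

\smallskip\noindent\textbf{Step 2. The solution map.}
For $(w,\eta)$ in the ball, the data $F,g,G$ satisfy \eqref{eq:compat}. Let $\tilde w$ be the solution given by Theorem~\ref{thm:lin}, and set
\[
f=(A\nabla\tilde w+F)_3\big|_{W\times\T},\qquad\tilde\eta=m^{-1}\I f.
\]
The field $A\nabla\tilde w+F$ is continuous on $\overline{D_L}\times\T$ and tangent to $\partial\mathcal A\times\T$, whose normal at the trailing edge is vertical. So $f=0$ at $x=0$, and $\tilde\eta=\tilde\eta_x=0$ there. Since $\tilde\eta_x=f/m-m'm^{-2}\I f$ and $m'$ decays exponentially, Lemma~\ref{lem:calc} gives $\|\tilde\eta_x\|\le C\|f\|$. Thus $\mathcal S(w,\eta)=(\tilde w,\tilde\eta)$ belongs to $\mathcal Y$. The fixed points of $\mathcal S$ are exactly the solutions of Problem~\ref{prob:ref} in the ball.

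\smallskip\noindent\textbf{Step 3. The fixed point.}
By Step~1 and Theorem~\ref{thm:lin}, the Lipschitz constant of $\mathcal S$ is at most $C(\delta_0+e^{-\mu L})$, and $\|\mathcal S(0)\|_{\mathcal Y}\le C\kappa$. Choose $\delta_0$ and $L_0$ so that the Lipschitz constant is at most $\frac12$. Then decrease $c_0$ and increase $L_0$ so that
\[
C\kappa L\le C(c_0+Le^{-\mu L})\le\delta_0/2\qquad\text{for }L\ge L_0.
\]
Now $\mathcal S$ is a contraction of the ball into itself, and its fixed point has norm at most $2C\kappa$.
\end{proof}

\section{Recovery of the flow and proof of Theorem~\ref{thm:main}}\label{sec:recovery}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1. The flow and the sheet.}
Let $(w,\eta)$ be given by Theorem~\ref{thm:ref}. For small $c_0$ and large $L_0$, \eqref{eq:xi} gives $|P|\le\frac12$. Thus $\Phi$ is a $C^{1,\alpha}$ diffeomorphism, and the sheet joins the wing with this regularity. Define $\varphi$ by \eqref{eq:good}. Estimate \eqref{eq:mainest} follows from \eqref{eq:v}, \eqref{eq:xi} and Lemma~\ref{lem:calc}. It implies property~1 of the Main Problem. Properties 2, 3 and 5 hold by Section~\ref{sec:reform}.

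\smallskip\noindent\textbf{Step 2. The upstream state.}
On the exit, $|u|=U$, $u_1>0$ and $|u_2|+|u_3|\le C\kappa$. Hence the total mass flux is
\begin{equation}\label{eq:flux}
\int_{\mathcal C_L}\rho u_1=4\pi h\rho_UU+O(\kappa^2).
\end{equation}
Let $U_-$ be the subsonic speed of the uniform stream with this flux. Then $|U_--U|\le C\kappa^2$. For $x<-\ell-1$, put $\hat\varphi=\varphi-U_-x$ and $J=j(u)-j(U_-e_1)$. The field $J$ is divergence free and tangent to the walls, and $J\cdot\nabla\hat\varphi\ge c|\nabla\hat\varphi|^2$ by \eqref{eq:j}. For $x'<x''<-\ell-1$, we get
\[
c\int_{\{x'<x<x''\}}|\nabla\hat\varphi|^2\le\int_{\mathcal C_{x''}}J_1\hat\varphi-\int_{\mathcal C_{x'}}J_1\hat\varphi\le C,
\]
because on each cross-section $J_1$ has mean zero and $\hat\varphi$ has bounded oscillation. Since $u$ is uniformly continuous, property~4 follows.

\smallskip\noindent\textbf{Step 3. Uniqueness.}
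For any solution of the form \eqref{eq:Phi} satisfying \eqref{eq:mainest}, define $w$ by \eqref{eq:good}. By \eqref{eq:v} and \eqref{eq:xi}, $\|(w,\eta)\|_{\mathcal Y}\le C'\kappa$. After a further adjustment of $c_0$ and $L_0$, this is at most $\delta_0/L$, and Theorem~\ref{thm:ref} applies.
\end{proof}

We also record an exact formula for the drag. For a flow with properties 1--4, let $\rho_-,p_-$ be the upstream density and pressure, and put $\hat u=u-U_-e_1$. Define
\[
E_0=p_--p-\rho_-U_-\hat u_1,\qquad E_1=p-p_-+\rho u\cdot\hat u.
\]
With $Q(s)=\hat u\cdot Dj(U_-e_1+s\hat u)\hat u$, Taylor's formula and \eqref{eq:j} give
\begin{equation}\label{eq:E}
E_0=\int_0^1(1-s)Q(s)\,ds,\qquad E_1=\int_0^1sQ(s)\,ds.
\end{equation}
We have $0\le Q\le C|\hat u|^2$. For $s\le\frac12$, the speed $|U_-e_1+s\hat u|$ is at most $(U_-+c_*)/2$, so $Q(s)\ge c|\hat u|^2$. Hence
\begin{equation}\label{eq:Ebounds}
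c|\hat u|^2\le E_0,E_1\le C|\hat u|^2,
\end{equation}
with constants that depend only on the gas and $U_-$.

\begin{lemma}\label{lem:drag}
For every flow with properties 1--4 and every $x\in(1,L)$,
\[
\Drag=\int_{\mathcal C_x}\bigl(\rho(u_2^2+u_3^2)-E_1\bigr).
\]
\end{lemma}
\begin{proof}
The field $\rho u\hat u_1+(p-p_-)e_1$ is divergence free by \eqref{eq:euler}. It tends to zero upstream and is tangent to the walls. Its normal component is continuous across $\Sigma$, and its flux into the wing is $\Drag$. Hence its flux through $\mathcal C_x$ is $-\Drag$. Its first component equals $E_1-\rho(u_2^2+u_3^2)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:prandtl}}\label{sec:prandtl}

\begin{proof}
\textbf{Step 1. The lifting-surface problem.}
The field $F^1=\curl(j_0\times\zeta^1)$ is divergence free, has compact support, and satisfies $[F^1_3]=0$. So \eqref{eq:LS} is Problem~\ref{prob:lin} with $L=\infty$ and $F=F^1$. Theorem~\ref{thm:lin} gives existence and uniqueness, and shows that each $\Gamma^1_k$ is a bounded linear functional of $\zeta^1$. We show that this functional is nonzero for every $k\ge1$.

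By Lemma~\ref{lem:ref}, $j_{0,1}>0$ near the trailing edge. We can therefore choose $f\in C^{1,\alpha}(\R)$, supported near zero, such that
\[
\tilde f(x)=f(x)\,j_{0,1}(x,\tau(x))
\]
is nondecreasing on $(-\ell,0]$ and equals one near $x=0$. Up to normalization, take $\zeta^1=f(x)\chi(z)\cos(ky)e_3$. Then $w^1$ may be taken odd. On the upper surface of the profile,
\[
F^1\cdot(-\tau',0,1)=-\tilde f'(x)\cos ky.
\]
Thus $-w^1_k$ solves the homogeneous equation \eqref{eq:mode} in $D^+_\infty$. Its outward conormal derivative on the profile is nonnegative, is not identically zero, and vanishes near the edge. If $\Gamma^1_k$ were zero, $-w^1_k$ would vanish on the axis on both sides of the profile. It would then be positive in $D_\infty^+$ by the maximum principle, and Lemma~\ref{lem:edge}(ii) would make its gradient unbounded. Hence $\Gamma^1_k\ne0$.

\smallskip\noindent\textbf{Step 2. The limit near the wing.}
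Let $(w,\eta)$ be the solution for $\zeta=\eps\zeta^1$. We have $L_\eps\to\infty$ and $\kappa\le2\eps$ for small $\eps$. Since $\sigma\ge\sigma_0/2$, the bound $\|\eta_x\|\le C\eps$ gives $|\eta_x|+|\eta_{xy}|\le C\eps$. Integrating in $x$, we obtain the pointwise bounds
\begin{equation}\label{eq:pointwise}
|\xi|+|P|\le C\eps(1+x_+),\qquad|F-\eps F^1|\le C\eps^2(1+x_+),\qquad|g|\le C\eps^2.
\end{equation}
The flux of $A\nabla w+F$ is the same through all cross-sections. Evaluating it upstream with \eqref{eq:M} and \eqref{eq:flux}, we see that it is $O(\eps^2)$.

The fields $\eps^{-1}\nabla w$ are bounded in $C^\alpha$. By \eqref{eq:pointwise}, every locally uniform limit is the gradient of a solution of Problem~\ref{prob:lin} with $L=\infty$ and $F=F^1$. Uniqueness gives $\eps^{-1}\nabla w\to\nabla w^1$ locally uniformly. Integration along paths around the wing proves (i).

\smallskip\noindent\textbf{Step 3. The drag.}
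Let $x_\eps=\min\{L_\eps/2,\eps^{-1/2}\}$. Then
\[
\eps x_\eps\to0,\qquad e^{-2\mu x_\eps}=o(\eps),\qquad L_\eps-x_\eps\to\infty.
\]
Consider a locally uniform limit $\nabla w^\sharp$ of the translates $\eps^{-1}\nabla w(x_\eps+\cdot,\cdot,\cdot)$. By \eqref{eq:pointwise} and Step~2, it is bounded and satisfies
\[
\dv(Dj(Ue_1)\nabla w^\sharp)=0\ \text{ for }z\ne0,\qquad[w^\sharp]=\Gamma^1,\qquad[w^\sharp_z]=0,\qquad w^\sharp_z|_{z=\pm h}=0.
\]
It also has zero flux. The same conditions hold for
\[
w^\infty(y,z)=\pm\frac12\sum_k\Gamma^1_k\,\frac{\cosh k(h\mp z)}{\cosh kh}\,e^{iky},\qquad\pm z>0.
\]
After reflection in the walls, $w^\sharp-w^\infty$ is an entire solution, with bounded gradient, of an elliptic equation with constant coefficients. It is therefore affine. Periodicity, the wall condition and the flux condition make it constant.

By \eqref{eq:v}, Lemma~\ref{lem:ref} and $|U_--U|\le C\eps^2$, we conclude that
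\[
\hat u\circ\Phi=\eps\nabla w^\infty+o(\eps)\qquad\text{uniformly on }\mathcal C_{x_\eps}.
\]
On this cross-section $D\Phi\to I$. Since $w^\infty_x=0$, \eqref{eq:E} gives $E_1\circ\Phi=\frac12\rho_U\eps^2|\nabla w^\infty|^2+o(\eps^2)$. Lemma~\ref{lem:drag} now yields
\[
\eps^{-2}\Drag\to\frac{\rho_U}2\int_{\T\times(-h,h)}|\nabla w^\infty|^2=\frac{\pi\rho_U}2\sum_kk\tanh(kh)\,|\Gamma^1_k|^2.
\]

\smallskip\noindent\textbf{Step 4. The long-wake limit.}
For $x>1$, the circulation $\Gamma=[w]$ satisfies $\Gamma_x=[u_1+\eta_xu_3]$ and $\Gamma_y=[u_2+\eta_yu_3]$. The mean velocity $\bar u=\frac12(u^++u^-)$ is tangent to the sheet, and $\bar u\cdot[u]=\frac12[\,|u|^2]=0$. Hence
\begin{equation}\label{eq:transport}
u_1^\pm\eta_x+u_2^\pm\eta_y=u_3^\pm,\qquad\bar u_1\Gamma_x+\bar u_2\Gamma_y=0.
\end{equation}
Let $t=\eps x$, and regard $\eta$, $\Gamma^\eps=\Gamma/\eps$ and $V^\eps=(u_2,u_3)/\eps$ as functions of $t$. By \eqref{eq:mainest} and the bound on $g=\Gamma_x$, the functions $\eta$ and $\Gamma^\eps$ are uniformly Lipschitz in $t\ge0$. Their Fourier coefficients are bounded by $Ce^{-\sigma_0|k|/2}$. This gives the asserted compactness, and (i) gives the initial values.

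For $t$ in a compact subset of $(0,T)$, we have $u_1\to U$ and $\rho\to\rho_U$ uniformly. On each side of $z=0$, the fields $V^\eps\circ\Phi$ are bounded in $C^\alpha$ with respect to $(y,z)$, uniformly in $t$. Along a subsequence, these fields and their traces therefore converge weakly-$*$ in $L^\infty$. The maps $(y,z)\mapsto(y,z+\chi\eta)$ converge in $C^1$, uniformly in $t$. Off the sheet,
\[
\partial_yV^\eps_3=\partial_zV^\eps_2,\qquad\partial_y(\rho V_2^\eps)+\partial_z(\rho V_3^\eps)=-\partial_t(\rho u_1),
\]
and the last term tends to zero in distributions. On the sheet, $[V_2^\eps+\eta_yV_3^\eps]=\Gamma^\eps_y$, and \eqref{eq:transport} reads
\[
u_1^\pm\eta_t+V_2^{\eps,\pm}\eta_y=V_3^{\eps,\pm},\qquad\bar u_1\Gamma^\eps_t+\tfrac12(V_2^{\eps,+}+V_2^{\eps,-})\Gamma^\eps_y=0.
\]
On the walls, $V_3^\eps=0$ and $\int_\T V_2^\eps\,dy=0$. Each product above has a uniformly convergent factor. All these relations therefore pass to the limit, which proves (iii).
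\end{proof}

\section{Proof of Theorem~\ref{thm:rollup}}\label{sec:virial}

\begin{proof}
In Steps 1--3, the constants depend only on the gas, $h$ and $U_-$.

\smallskip\noindent\textbf{Step 1. The virial identity.}
The curve $\Sigma_x$ divides $\mathcal C_x$ into an upper part $\mathcal C_x^+$ and a lower part $\mathcal C_x^-$. The mass fluxes $m_\pm$ through these parts are positive and independent of $x$, and their sum is $4\pi h\rho_-U_-$. So there is $z_0\in(-h,h)$ with
\[
m_\pm=2\pi\rho_-U_-(h\mp z_0).
\]
Let $\hat\varphi=\varphi-U_-x$, and let $\hat\varphi_\pm(x)$ be the mean of $\hat\varphi(x,\cdot,\pm h)$ over $\T$. Define
\[
\mathcal V(x)=\sum_\pm\int_{\mathcal C_x^\pm}\rho u_1\bigl(\hat\varphi-\hat\varphi_\pm+(z-z_0)u_3\bigr).
\]
To differentiate $\mathcal V$, consider the field
\[
Y=\rho u\bigl(\hat\varphi+(z-z_0)u_3\bigr)+(z-z_0)(p-p_-)e_3.
\]
Conservation of mass and of vertical momentum give $\dv Y=E_1+\rho u_3^2$. The normal component of $Y$ is continuous across $\Sigma$. Its outward normal component on the wall $z=\pm h$ is $(h\mp z_0)(p-p_-)$. Moreover,
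\[
\mathcal V=\int_{\mathcal C_x}Y_1-\sum_\pm m_\pm\hat\varphi_\pm,\qquad
m_\pm\hat\varphi_\pm'=(h\mp z_0)\int_\T\rho_-U_-\hat u_1\big|_{z=\pm h}\,dy.
\]
The divergence theorem therefore gives
\begin{equation}\label{eq:virial}
\mathcal V'(x)=\int_{\mathcal C_x}(E_1+\rho u_3^2)+\sum_\pm(h\mp z_0)\int_\T E_0\big|_{z=\pm h}\,dy.
\end{equation}
Set
\[
\mathcal E(x)=\int_{\mathcal C_x}|\hat u|^2+\sum_\pm m_\pm\int_\T|\hat u|^2\big|_{z=\pm h}\,dy.
\]
By \eqref{eq:Ebounds}, \eqref{eq:virial} and Lemma~\ref{lem:drag},
\begin{equation}\label{eq:lower}
\mathcal V'\ge c\,\mathcal E,\qquad|\Drag|\le C\mathcal E.
\end{equation}

\smallskip\noindent\textbf{Step 2. Growth of the length.}
A point of $\mathcal C_x^+$ can be joined to the upper wall as follows. Move upwards until the wall or $\Sigma_x$ is reached. In the second case, follow the side of $\Sigma_x$ that faces $\mathcal C_x^+$ to a highest point of the curve, and move upwards again. The same construction applies to $\mathcal C_x^-$. Since $|u|<c_*$ and $|\Sigma_x|\ge2\pi$, we get $|\hat\varphi-\hat\varphi_\pm|\le C|\Sigma_x|$ on $\mathcal C_x^\pm$. Thus $|\mathcal V(x)|\le C|\Sigma_x|$. Integrating \eqref{eq:lower} proves (i).

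\smallskip\noindent\textbf{Step 3. Graphs.}
If $\Sigma_x$ is a graph, each point of $\mathcal C_x^\pm$ is joined to its wall by a vertical segment. Hence
\begin{equation}\label{eq:vertical}
|\hat\varphi(x,y,z)-\hat\varphi_\pm(x)|\le\int_{-h}^h|u_3(x,y,z')|\,dz'+\int_\T|u_2(x,y',\pm h)|\,dy'.
\end{equation}
We multiply by $\rho u_1\in(0,C]$ and integrate over $\mathcal C_x^\pm$. The second term acquires the factor $m_\pm\le Cm_\pm^{1/2}$. It follows that $\mathcal V^2\le C\mathcal E$, and \eqref{eq:lower} gives the Riccati inequality
\begin{equation}\label{eq:riccati}
\mathcal V'\ge c\,(\mathcal V^2+|\Drag|).
\end{equation}
If $\Drag\ne0$, the derivative of $\arctan(\mathcal V/|\Drag|^{1/2})$ is at least $c|\Drag|^{1/2}$ on $(1,L)$. This proves (ii).

\smallskip\noindent\textbf{Step 4. Infinite wakes.}
Let $L=\infty$. A solution of \eqref{eq:riccati} that is positive somewhere blows up at a finite $x$. So $\mathcal V\le0$, and \eqref{eq:lower} gives $\int_2^\infty\mathcal E<\infty$. Choose $x_n\to\infty$ with $\mathcal E(x_n)\to0$, and let $\Gamma(x,y)=[\varphi]$ on the graph $z=\eta(x,y)$. By \eqref{eq:vertical}, the $L^2(\T)$ distance from $\Gamma(x_n,\cdot)$ to the constants tends to zero. Since $\Gamma_y=[u_2+\eta_yu_3]$ is bounded, the oscillation of $\Gamma(x_n,\cdot)$ tends to zero too.

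The identities \eqref{eq:transport} hold for every sheet that is a graph. Thus the $C^1$ function $\Gamma$ is constant along each solution of $dy/dx=\bar u_2/\bar u_1$. The right side of this equation is bounded and continuous, so through every point there passes a solution defined for all $x>1$. Hence $\Gamma$ is constant, and the tangential part of $[u]$ vanishes. The normal part vanishes by property~3. This proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} T.~Alazard and C.~Zuily, Virial theorems and equipartition of energy for water-waves, arXiv:2304.07872.
\bibitem{Alinhac} S.~Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.
\bibitem{Bae} M.~Bae, Stability of contact discontinuity for steady Euler system in infinite duct, \emph{Z. Angew. Math. Phys.} 64 (2013), 917--936.
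\bibitem{BP} M.~Bae and H.~Park, Contact discontinuities for 3-D axisymmetric inviscid compressible flows in infinitely long cylinders, \emph{J. Differential Equations} 267 (2019), 2824--2873.
\bibitem{BY} M.~Bae and J.-S.~Yoon, Contact discontinuities for 3-D axisymmetric flows with nonzero swirl, arXiv:2609.19821.
\bibitem{Bers} L.~Bers, Existence and uniqueness of a subsonic flow past a given profile, \emph{Comm. Pure Appl. Math.} 7 (1954), 441--504.
\bibitem{CO} R.~E.~Caflisch and O.~F.~Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, \emph{SIAM J. Math. Anal.} 20 (1989), 293--307.
\bibitem{CHWX} G.-Q.~Chen, F.-M.~Huang, T.-Y.~Wang and W.~Xiang, Steady Euler flows with large vorticity and characteristic discontinuities in arbitrary infinitely long nozzles, \emph{Adv. Math.} 346 (2019), 946--1008.
\bibitem{CDY} J.~Chen, X.~Deng and X.~You, Steady Euler flows with contact discontinuities in infinitely long nozzles, arXiv:2607.04804.
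\bibitem{CXZ} J.~Chen, Z.~Xin and A.~Zang, Subsonic flows past a profile with a vortex line at the trailing edge, \emph{SIAM J. Math. Anal.} 54 (2022); arXiv:2008.06770.
\bibitem{CYZ} J.~Chen, X.~You and A.~Zang, Subsonic Euler flows past an airfoil with an attached contact discontinuity in a semi-infinite nozzle, arXiv:2611.36841.
\bibitem{DO} G.-C.~Dong and B.~Ou, Subsonic flows around a body in space, \emph{Comm. Partial Differential Equations} 18 (1993), 355--379.
\bibitem{DR} J.~Duchon and R.~Robert, Global vortex sheet solutions of Euler equations in the plane, \emph{J. Differential Equations} 73 (1988), 215--224.
\bibitem{FG} R.~Finn and D.~Gilbarg, Three-dimensional subsonic flows, and asymptotic estimates for elliptic partial differential equations, \emph{Acta Math.} 98 (1957), 265--296.
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
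\bibitem{Krasny} R.~Krasny, Computation of vortex sheet roll-up in the Trefftz plane, \emph{J. Fluid Mech.} 184 (1987), 123--155.
\bibitem{Lieb} G.~M.~Lieberman, \emph{Oblique Derivative Problems for Elliptic Equations}, World Scientific, 2013.
\bibitem{Oz} W.~S.~O\.za\'nski, An analysis of aerodynamic properties of delta wings, arXiv:2609.15957.
\bibitem{Prandtl} L.~Prandtl, Tragfl\"ugeltheorie. I.~Mitteilung, \emph{Nachr. Ges. Wiss. G\"ottingen, Math.-Phys. Kl.} (1918), 451--477.
\bibitem{SS} J.~R.~Spreiter and A.~H.~Sacks, The rolling up of the trailing vortex sheet and its effect on the downwash behind wings, \emph{J. Aeronaut. Sci.} 18 (1951), 21--32.
\bibitem{SSBF} C.~Sulem, P.-L.~Sulem, C.~Bardos and U.~Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, \emph{Comm. Math. Phys.} 80 (1981), 485--516.
\bibitem{WY} Y.-G.~Wang and F.~Yu, Structural stability of supersonic contact discontinuities in three-dimensional compressible steady flows, arXiv:1407.1464.
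\bibitem{WZ} S.~Weng and Z.~Zhang, Subsonic flows with a contact discontinuity in a finitely long axisymmetric cylinder, arXiv:2308.02758.
\bibitem{XX} C.~Xie and Z.~Xin, Global subsonic and subsonic-sonic flows through infinitely long nozzles, \emph{Indiana Univ. Math. J.} 56 (2007), 2991--3023.
\end{thebibliography}
\end{document}
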